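\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\kk}{\mathbf k}
\newcommand{\DD}{\mathfrak D}
\newcommand{\Fr}{\operatorname{Fr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\head}[1]{\section*{#1}}
\newcommand{\subhead}[1]{\medskip\noindent{\bf #1.}\ }
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\title[The equivalence problem for real algebraic submanifolds]
{On the local equivalence problem for real algebraic submanifolds of
complex space: finiteness in the minimal case, undecidability in general}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Poincar\'e's local equivalence problem in finite terms for real
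algebraic submanifolds of $\C^n$ which are minimal at a Zariski-generic
point. At every point, even a nonminimal or a CR singular one, formal,
holomorphic and algebraic equivalence coincide with equivalence up to a
finite order, computable from the dimension and the degree. This yields a
decision algorithm, a finite complete system of invariants, and the
convergence of formal equivalences between holomorphically nondegenerate real
algebraic hypersurfaces in all dimensions. Without minimality, we show that
the equivalence problem for real algebraic CR manifolds is algorithmically
unsolvable, and that formal equivalence does not imply holomorphic
equivalence.

\medskip\noindent
{\sc R\'esum\'e.} Pour les sous-vari\'et\'es alg\'ebriques r\'eelles de
$\C^n$ minimales en un point g\'en\'erique, les \'equivalences formelle,
holomorphe et alg\'ebrique co\"\i ncident en tout point et se lisent sur un
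jet d'ordre calculable. Sans minimalit\'e, le probl\`eme d'\'equivalence des
vari\'et\'es CR alg\'ebriques r\'eelles est ind\'ecidable, et l'\'equivalence
formelle n'entra\^\i ne pas l'\'equivalence holomorphe.
\end{abstract}

\maketitle

\head{\S1. Introduction}

When are two germs of real submanifolds of $\C^n$ biholomorphic? The question
goes back to Poincar\'e [23]. For Levi-nondegenerate hypersurfaces, the
normal form of Chern and Moser [7] answers it with an infinite list of
numbers. A real algebraic manifold, however, is a finite object, and one
hopes for a finite answer. Webster's algebraicity theorem [27] supports this
hope, as do its extensions by Baouendi--Ebenfelt--Rothschild [3],
Coupet--Meylan--Sukhov [8] and Zaitsev [28], which Merker [17] unified into a
sharp estimate of the transcendence degree. These theorems require only that
the source be minimal at a Zariski-generic point. But they concern
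\emph{convergent} maps, which may be studied at a nearby point of one's
choice. A computation with jets produces only \emph{formal} maps, and these
are tied to their base point.

Formal equivalence was known to imply algebraic equivalence when the base
point is itself minimal [4,\,18], when it is Zariski-generic [5], when the CR
orbits have constant codimension one [19,\,21], and for hypersurfaces of
$\C^2$, where Kossovskiy--Lamel--Stolovitch [12] use multisummability. On the
other side, formal equivalence does not imply holomorphic equivalence for the
surfaces of Moser--Webster [22], which are not CR, nor for the hypersurfaces
of Kossovskiy--Shafikov [13], which are not algebraic. The survey [20]
discusses the problems left open. Starting from the method of [8,\,17], we
show that the hope of a finite answer is fulfilled at \emph{all} points of a
manifold which is minimal somewhere, and that no algorithm can fulfil it for
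nowhere minimal CR manifolds.

\head{\S2. Presentation of the main results}

\subhead{2.1. Four notions of equivalence}
All germs are centered at the origin and all maps fix it. A power series is
\emph{algebraic} if it is algebraic over the field of rational functions.
Over $\C$ it then converges. A bar over a series conjugates its coefficients.

A \emph{real algebraic submanifold} $M\subset\C^n$ is a real analytic
submanifold contained in a real algebraic set of the same dimension. Its germ
has an algebraic parametrization $t=\psi(x)$, $x\in\R^{\dim M}$, and
algebraic defining functions $\rho(t,\bar t)$ with independent differentials
at $0$. We say that $M$ has \emph{degree $\le D$} if these can be chosen to
be polynomials of degree $\le D$. We do not assume that $M$ is CR at $0$.
Outside a proper real algebraic subset, $M$ is CR and its CR orbits have a
constant codimension. If this codimension is zero, $M$ is \emph{minimal at a
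Zariski-generic point}. For a hypersurface this means that $M$ is not
Levi-flat.

Let $M'=\{\rho'=0\}\subset\C^n$ have the same dimension as $M$. An invertible
formal map $f\in\C[[t]]^n$ is a \emph{$k$-equivalence} if
$$
\rho'\bigl(f(\psi(x)),\bar f(\bar\psi(x))\bigr)=O(|x|^{k+1}),
$$
and a \emph{formal equivalence} if this series is zero. A formal equivalence
is called \emph{holomorphic} if it converges, and \emph{algebraic} if its
components are algebraic.

\begin{stmt}{Problem 2.2}
Decide from the equations of $M$ and $M'$ whether the two germs are
equivalent, and compare the four notions.
\end{stmt}

\subhead{2.3. The minimal case}
Our first theorem puts no condition on the base point, and assumes no
nondegeneracy.

\begin{stmt}{Theorem 2.4}
There is a computable function $k(n,D)$ with the following property. Let
$M,M'\subset\C^n$ be germs of real algebraic submanifolds of the same
dimension and of degree $\le D$, with $M$ minimal at a Zariski-generic point.
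Then the following are equivalent:
\begin{enumerate}
\item $M$ and $M'$ are $k(n,D)$-equivalent;
\item they are formally equivalent;
\item they are holomorphically equivalent;
\item they are algebraically equivalent.
\end{enumerate}
\end{stmt}

Behind it lies an approximation theorem for arbitrary targets and maps of
arbitrary rank, which holds under a weaker hypothesis. Call the germ $M$
\emph{relatively minimal} if, for some $c\ge0$, there is an algebraic map
$(\C^n,0)\to(\C^c,0)$ which restricts to a submersion $(M,0)\to(\R^c,0)$, and
if the CR orbits have codimension $c$ at a Zariski-generic point. The case
$c=0$ is that of Theorem 2.4. A CR manifold is also relatively minimal at
each point whose orbit has maximal dimension ([3, Lemma 3.4.1] or
[17, Corollary 7.7], applied in the intrinsic complexification). In
particular, \emph{every smooth real algebraic hypersurface is relatively
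minimal at every point}.

\begin{stmt}{Theorem 2.5}
Let $M\subset\C^n$ be relatively minimal, and let
$\rho'(t,\bar t,t',\bar t')$ be a finite system of algebraic series vanishing
at the origin of $\C^n\times\C^{n'}$. For every $\ell$ there is an integer
$\beta$ with the following property. If $f\in\C[[t]]^{n'}$ satisfies
$\rho'(t,\bar t,f,\bar f)=O(|t|^{\beta+1})$ on $M$, then some algebraic map
$F$, with the same $\ell$-jet as $f$, satisfies $\rho'(t,\bar t,F,\bar F)=0$
on $M$.
\end{stmt}

For $f$ a convergent exact solution and $M$ a CR manifold with orbits of
constant dimension, this is a theorem of Mir [19], preceded by
[17, \S11.6] and [4,\,14,\,18]. We also bound the complexity of $F$
(Theorem 6.2). For earlier bounds on the degrees of convergent maps, under
nondegeneracy conditions, see [15,\,28].

\subhead{2.6. The nowhere minimal case}
Among CR manifolds, Theorem 2.5 leaves out only certain points of nowhere
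minimal manifolds at which the orbit dimension drops. There the equivalence
problem has no solution.

\begin{stmt}{Theorem 2.7}
There are an integer $n$ and two families $M_a,M'_a\subset\C^n$, $a\in\N$, of
CR-generic real algebraic submanifolds through $0$, defined by polynomials in
$(a,\Re t,\Im t)$ with rational coefficients, such that:
\begin{enumerate}
\item $M_a$ and $M'_a$ are formally equivalent for every $a$;
\item they are holomorphically equivalent if and only if they are
algebraically equivalent;
\item the set of $a$ for which this happens is not recursive.
\end{enumerate}
For two other families of the same kind, the set of $a$ for which the germs
are formally equivalent is not recursive.
\end{stmt}

So the formal, holomorphic and algebraic equivalence problems are all
undecidable, already for a fixed dimension and a fixed degree. The reason is
that they contain all linear partial differential equations. Consider a
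system
\begin{equation}
\mathsf a_0(v)\,g+\sum_{j=1}^r\mathsf a_j(v)\,\frac{\partial g}{\partial v_j}
=h(v),\qquad v=(v_1,\dots,v_r),\tag{2.8}
\end{equation}
of $N_1$ equations in $N_2$ unknowns, where the matrices $\mathsf a_j$ and
the vector $h$ have entries in $\R[v]$. The value $g(0)$ is not prescribed.

\begin{stmt}{Theorem 2.9}
To the system {\rm(2.8)} one can attach two CR-generic real algebraic
submanifolds $M,M'$ of $\C^{3r+N_1+N_2+16}$, given explicitly by {\rm(8.2)},
such that:
\begin{enumerate}
\item they are formally equivalent if and only if {\rm(2.8)} has a formal
power series solution;
\item if they are holomorphically equivalent, then {\rm(2.8)} has a
convergent solution;
\item if {\rm(2.8)} has a polynomial solution, then they are equivalent by a
polynomial map.
\end{enumerate}
\end{stmt}

\head{\S3. Four corollaries}

\begin{stmt}{Corollary 3.1}
There is an algorithm which decides whether two germs of real algebraic
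submanifolds, given by polynomials with real algebraic coefficients and
independent differentials, are holomorphically equivalent, provided the first
is relatively minimal. In particular the problem is decidable for smooth
hypersurfaces.
\end{stmt}

\begin{proof}
For $k=1,2,\dots$, decide by Tarski's theorem [26] whether there is a
$k$-equivalence, and whether there is an algebraic equivalence of complexity
$\le k$ (see \S4.1 and \S6.1). By Theorem 2.5 with $\ell=1$, for some $k$
either the first answer is negative or the second is positive.
\end{proof}

Let $\mathcal S$ be the set of systems $\rho$ of $d$ real polynomials of
degree $\le D$ on $\C^n$, vanishing and with independent differentials at
$0$, whose zero germ $M_\rho$ is minimal at a Zariski-generic point. It is
semialgebraic by \S6.1.

\begin{stmt}{Corollary 3.2}
There is a semialgebraic map $\mathcal N\colon\mathcal S\to\mathcal S$ such
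that $M_{\mathcal N(\rho)}$ is holomorphically equivalent to $M_\rho$, and
such that $M_\rho$ and $M_{\rho'}$ are holomorphically equivalent if and only
if $\mathcal N(\rho)=\mathcal N(\rho')$. Thus the coefficients of
$\mathcal N(\rho)$ form a finite complete system of invariants.
\end{stmt}

\begin{proof}
By Theorem 2.4 and quantifier elimination, the equivalence relation is
semialgebraic. Such a relation admits a semialgebraic choice of
representatives [10, Chapter 6, \S1].
\end{proof}

As in [17], write $\nabla^{tr}(f)$ for the transcendence degree of
$\C(t)(f)$ over $\C(t)$. It makes sense for a formal map.

\begin{stmt}{Corollary 3.3}
Let $M$ be real algebraic, CR-generic, and minimal at a Zariski-generic
point.
\begin{enumerate}
\item If $M$ is holomorphically nondegenerate, every formal equivalence from
$M$ to a real algebraic submanifold is algebraic, hence convergent.
\item Every formal map which satisfies on $M$ the equations of a real
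algebraic set containing no germ of complex curve is algebraic, hence
convergent.
\end{enumerate}
\end{stmt}

\begin{proof}
Proposition 4.9 gives a convergent map with the same $1$-jet and the same
transcendence degree, satisfying the same equations. This map is algebraic,
by [3] in the first case and by [28] in the second (these are Corollaries 3.2
and 3.5 of [17]). Hence $\nabla^{tr}(f)=0$.
\end{proof}

Part (1) applies at every point of every holomorphically nondegenerate real
algebraic hypersurface of $\C^n$, $n\ge2$. The case $n=2$ is in [12].

\begin{stmt}{Corollary 3.4}
There are two germs of CR-generic real algebraic submanifolds of $\C^{21}$
which are formally equivalent but not holomorphically equivalent.
\end{stmt}

\begin{proof}
Apply Theorem 2.9 to Euler's equation $(1-v)g-v^2g'=1$, whose only formal
solution is $\sum k!\,v^k$.
\end{proof}

\subhead{3.5. Summary of the proofs}
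The key to [17] is its Proposition 4.16: algebraically independent
holomorphic functions remain independent on $M$ when their conjugates are
adjoined. We prove this for formal series. We cannot move to a nearby point,
so we let the Segre chains start from the generic point of the \emph{field}
of formal meromorphic functions. The proof is purely algebraic and valid over
any real closed field. Applied over an ultrapower of $\R$, as in [6], it
yields the uniform bound $k(n,D)$.

On a nowhere minimal manifold, an equivalence may involve arbitrary first
integrals of the CR orbits. We arrange for these to be the invariants of a
vector field modelled on Roberts' counterexample [25] to Hilbert's fourteenth
problem. One Taylor coefficient of such an invariant is an arbitrary series
$g(v)$, and certain others are its partial derivatives. So algebraic
conditions on first integrals become differential equations.

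\subhead{3.6. Organization of the article}
\S4 proves the approximation of exact formal solutions, granted the
independence statement, which occupies \S5. Theorems 2.4 and 2.5 follow in
\S6. The invariants are constructed in \S7, and Theorems 2.9 and 2.7 are
proved in \S8.

\head{\S4. Algebraic approximation of formal mappings}

\subhead{4.1. The formal setting}
Let $R$ be a real closed field, $K=R(i)$, and let
$K\langle x\rangle\subset K[[x]]$ be the ring of algebraic series. Split
$x=(u,y)$, with $u=(u_1,\dots,u_c)$ and $y=(y_1,\dots,y_m)$. Let
$\psi\in K\langle x\rangle^n$ satisfy $\psi(0)=0$ and $\psi_j=u_j$ for
$j\le c$. Let $\varrho$ be the rank of $\partial\psi/\partial y$ over the
fraction field $\Fr K\langle x\rangle$. The vector fields
$$
\bar L_{I,J}\colon\ a\longmapsto
\det\frac{\partial(\psi_I,a)}{\partial y_J},
\qquad |I|=\varrho,\quad |J|=\varrho+1,
$$
annihilate $\psi$, and by Cramer's rule they span all the vector fields which
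do so. Call $\psi$ \emph{admissible} if these fields, their conjugates and
the iterated brackets of all of them span
$\partial/\partial y_1,\dots,\partial/\partial y_m$ over
$\Fr K\langle x\rangle$. Brackets of length $\le m$ then suffice, since the
rank increases with the length until it stabilizes.

If $R=\R$ and $\psi$ parametrizes $M$, the $\bar L_{I,J}$ span $T^{0,1}M$ at
a Zariski-generic point. A relatively minimal germ therefore has an
admissible parametrization, once the $c$ functions of \S2.3 are taken as the
first coordinates of $\C^n$ and of $M$.

A \emph{code} is a polynomial map $\mathsf P\in R[x,Y]^N$,
$Y=(Y_1,\dots,Y_N)$, with $\mathsf P(0,0)=0$ and
$\partial_Y\mathsf P(0,0)=0$. The equation $Y=\mathsf P(x,Y)$ has a unique
formal solution with $Y(0)=0$. This solution is algebraic, and its Taylor
coefficients are integer polynomials in the coefficients of $\mathsf P$.
Conversely, any finite family of algebraic series over $R$ without constant
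term forms the first components of such a solution. This is the Artin--Mazur
lemma [2], which expresses that $R\langle x\rangle$ is the henselization of
$R[x]_{(x)}$. We say that a family in
$K\langle x\rangle=R\langle x\rangle\oplus iR\langle x\rangle$ has
\emph{complexity $\le\nu$} if its real and imaginary parts arise in this way
from a code for which the degree, $N$, and the number of variables $x$ are
all at most $\nu$.

Given a finite system $\rho'$ in $K\langle x,t',\tau'\rangle$ vanishing at
$0$, we study the equation
\begin{equation}
\rho'\bigl(x,f(\psi(x)),\bar f(\bar\psi(x))\bigr)=0,
\qquad f\in K[[t]]^{n'},\quad f(0)=0.\tag{4.2}
\end{equation}

\begin{stmt}{Theorem 4.3}
Let $\psi$ be admissible and let $f$ be a formal solution of {\rm(4.2)}. For
every $\ell$ there is an algebraic solution with the same $\ell$-jet.
\end{stmt}

Put $\Omega=\Fr K[[x]]$ and $C=\Fr K[[u]]$, so that $C=K$ when $c=0$.
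Admissibility is used only in the next statement, which is proved in \S5.

\begin{stmt}{Proposition 4.4}
Let $\psi$ be admissible, and let $g_j=f_j(\psi)$ with $f_j\in K[[t]]$. If
$g_1,\dots,g_\kappa$ are algebraically independent over $C(\psi)$, then
$g_1,\dots,g_\kappa,\bar g_1,\dots,\bar g_\kappa$ are algebraically
independent over $C(y)$.
\end{stmt}

We also use the nested form of Artin's theorem [1], which was brought into
the subject in [14].

\begin{stmt}{Theorem 4.5 {\rm(Popescu [24])}}
Consider polynomial equations in unknowns $Z_1,\dots,Z_N$ with coefficients
in $R\langle X_1,\dots,X_p\rangle$, and a formal solution with
$Z_j\in R[[X_1,\dots,X_{p_j}]]$. Then there are solutions with
$Z_j\in R\langle X_1,\dots,X_{p_j}\rangle$ which agree with it to any
prescribed order.
\end{stmt}

\begin{stmt}{Lemma 4.6}
Let $E=(E_1,\dots,E_N)$ be polynomials over $K\langle x\rangle$ in two groups
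of variables, $B$ and $Z=(Z_1,\dots,Z_N)$. Let $\Xi=(b,z)$ be a zero of $E$
with entries in $K[[x]]$. Assume that $\det\partial_ZE(\Xi)\ne0$ and that the
entries of $b$ are algebraically independent over $K(x)$. Then every zero
$\Xi^*$ of $E$ which agrees with $\Xi$ to sufficiently high order satisfies
all the polynomial relations over $K\langle x\rangle$ that $\Xi$ satisfies.
\end{stmt}

\begin{proof}
Work over $\Fr K\langle x\rangle$, and let $\mathfrak P$ be the prime ideal
of relations of $\Xi$. Let $\mathfrak Q$ be a prime with
$(E)\subset\mathfrak Q\subset\mathfrak P$. The Jacobian determinant is not in
$\mathfrak Q$, so in the function field of $\mathfrak Q$ the $dZ_j$ are
combinations of the $dB_j$. Hence the dimension of $\mathfrak Q$ is at most
the number of variables $B$. The dimension of $\mathfrak P$ is at least this
number, so $\mathfrak Q=\mathfrak P$.

Thus $\mathfrak P$ is a minimal prime of $(E)$. Choose a polynomial
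$H\notin\mathfrak P$, with coefficients in $K\langle x\rangle$, which lies in
all the other minimal primes. If $\Xi^*$ is close enough to $\Xi$, then
$H(\Xi^*)\neq0$. The ideal of relations of $\Xi^*$ is a prime containing
$(E)$ but not $H$, so it contains $\mathfrak P$.
\end{proof}

\begin{proof}[Proof of Theorem 4.3]
Put $g=f(\psi)$, and renumber so that $g_1,\dots,g_\kappa$ is a transcendence
basis of $C(\psi,g)$ over $C(\psi)$. For $j>\kappa$, clearing denominators in
the minimal polynomial of $g_j$ gives
$P_j\in K[[u]][t,t'_1,\dots,t'_\kappa,t'_j]$ with $P_j(\psi,g)=0$ and
$\partial_{t'_j}P_j(\psi,g)\ne0$. Let $a$ be the finite family in $R[[u]]$ of
the real and imaginary parts of the coefficients of the $P_j$. We write
$P_j=P_j(a;t,t')$, now a polynomial over $\Z[i]$.

Renumber so that $a_1,\dots,a_\lambda$ is a transcendence basis of $R(u,a)$
over $R(u)$. For $l>\lambda$ choose in the same way a polynomial $S_l$ over
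$R$ with $S_l(u,a_1,\dots,a_\lambda,a_l)=0$ and $\partial_{a_l}S_l\neq0$ at
this point. Consider the equations
\begin{equation}
S_l(u,a^*)=0\quad(l>\lambda),\qquad
P_j\bigl(a^*;\psi,F(\psi)\bigr)=0\quad(j>\kappa),\tag{4.7}
\end{equation}
where $a^*$ has entries in $R[[u]]$ and $F$ has entries in $K[[t]]$. We claim
that
\begin{equation}
\text{\it if $(a^*,F)$ solves {\rm(4.7)} and is close enough to $(a,f)$, then
$F$ solves {\rm(4.2)}.}\tag{4.8}
\end{equation}

To see this, take a code $\mathsf P$ for $\rho'$, with solution
$Y(x,t',\tau')$. The family
$$
\Xi=\bigl(a,\ g,\ \bar g,\ Y(x,g,\bar g)\bigr)
$$
is a zero of the system formed by the $S_l$, the $P_j(a;\psi,t')$, the
$\bar P_j(a;\bar\psi,\tau')$, and $Y-\mathsf P(x,t',\tau',Y)$. Its subfamily
$$
b=(a_1,\dots,a_\lambda,\ g_1,\dots,g_\kappa,\ \bar g_1,\dots,\bar g_\kappa)
$$
is algebraically independent over $K(x)$. Indeed, $a_1,\dots,a_\lambda$ lie
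in $C$ and are independent over $K(u)$, the $y_l$ are independent over $C$,
and Proposition 4.4 applies to the rest. The Jacobian matrix of the system
with respect to the remaining unknowns is block triangular, and its diagonal
blocks have nonzero determinant at $\Xi$.

Since $a^*$ is real, the family $\Xi^*$ built in the same way from $(a^*,F)$
is a zero of the same system. Equation (4.2) is a set of linear relations
among the $Y$-components, so Lemma 4.6 proves (4.8).

It remains to solve (4.7) by algebraic series. Identify $u$ with
$(t_1,\dots,t_c)$. The second group of equations in (4.7) says that
$$
P_j\bigl(a^*(u);t,F(t)\bigr)=\sum_{l>c}\bigl(t_l-\psi_l(u,y)\bigr)\,H_{jl}(t,y)
$$
for some series $H_{jl}$. The unknowns $a^*(u)$, $F(t)$, $H(t,y)$ depend on
nested sets of variables, and $(a,f)$ provides a formal solution. After
separating real and imaginary parts, Theorem 4.5 gives algebraic solutions
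arbitrarily close to it.
\end{proof}

\begin{stmt}{Proposition 4.9}
Let $K=\C$, and let $\psi$ parametrize a CR-generic manifold which is minimal
at a Zariski-generic point. For every formal solution $f$ of {\rm(4.2)} and
every $\ell$, there is a convergent solution with the same $\ell$-jet and the
same transcendence degree.
\end{stmt}

\begin{proof}
Keep the notation above. Here $c=0$, so $a$ is constant. Since $d\psi(0)$ has
complex rank $n$, substitution of $\psi$ is injective on $\C[[t]]$. Hence
$\kappa=\nabla^{tr}(f)$, and (4.7) reads $P_j(t,F)=0$. Take an algebraic
solution $F$ so close to $f$ that the series
$\delta_j=\partial_{t'_j}P_j(t,F)$ are nonzero, and put
$\delta=\prod_{j>\kappa}\delta_j$.

We perturb $F$ as in Tougeron's implicit function theorem. Choose convergent
series $\phi_1,\dots,\phi_\kappa$ of high order which are algebraically
independent over $\C(t)$. Set
$$
\tilde F_j=F_j+\delta^2\phi_j\quad(j\le\kappa),\qquad
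\tilde F_j=F_j+\delta h_j\quad(j>\kappa).
$$
By Taylor's formula,
$P_j(t,\tilde F)=\delta\delta_jh_j+\delta^2B_j(t,\phi,h_j)$ with $B_j$ in the
ideal $(\phi,h_j^2)$. The equation $h_j+(\delta/\delta_j)B_j=0$ has a
convergent solution $h_j$ in the ideal $(\phi)$. By (4.8), $\tilde F$ solves
(4.2), and its transcendence degree is $\kappa$.
\end{proof}

\head{\S5. Segre chains issued from the generic point}

\subhead{5.1. Two fields and their intersection}
We now prove Proposition 4.4. Our tool is a classical lemma of differential
algebra [11], which plays the role of the reflection principle.

\begin{stmt}{Lemma 5.2}
Let a field $\mathbb F$ carry a set of derivations, with field of common
constants $\mathbb F_0$, and let $E$ be a subfield stable under these
derivations. Then $E$ and $\mathbb F_0$ are linearly disjoint over
$E\cap\mathbb F_0$.
\end{stmt}

\begin{proof}
Suppose that some $c_j\in\mathbb F_0$ are linearly dependent over $E$. Take a
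shortest relation $\sum e_jc_j=0$, normalized by $e_1=1$. Each derivation
produces a shorter relation, so it annihilates every $e_j$.
\end{proof}

Write $\partial_l=\partial/\partial y_l$. The common constants of the
$\partial_l$ in $\Omega$ form the field $C$, because $\Omega$ embeds in the
field of iterated Laurent series $C((y_1))\cdots((y_m))$. Let $\kk$ be the
algebraic closure of $C(y)$ in $\Omega$. It contains $\psi$ and $\bar\psi$,
and it is stable under the $\partial_l$. The Lie algebra
$\DD=\bigoplus_l\kk\,\partial_l$ acts on $\Omega$, and restriction identifies
it with the algebra of all $C$-derivations of $\kk$.

Let $\DD_1,\DD_2\subset\DD$ be the annihilators of $\psi$ and of $\bar\psi$.
Let $\Omega_j\subset\Omega$ be the field of constants of $\DD_j$, and let
$E_j=\kk\,\Omega_j$ be the compositum. By the chain rule, $f(\psi)\in\Omega_1$
and $\bar f(\bar\psi)\in\Omega_2$ for every formal series $f$.

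Choose a transcendence basis $\xi$ of $C(\psi)$ over $C$, and complete it to
a transcendence basis $(\xi,\omega)$ of $\kk$ over $C$. The dual fields
$\partial/\partial\xi_j$, $\partial/\partial\omega_j$ form a commuting basis
of $\DD$, and the $\partial/\partial\omega_j$ form a basis of $\DD_1$. Two
facts follow. First, $\kk\cap\Omega_1$ is algebraic over $C(\psi)$. Second,
the basis preserves $\Omega_1$, so $E_1$ is stable under $\DD$. The
symmetric statements hold for $\bar\psi$ and $E_2$.

We call \emph{generators} the fields $\partial/\partial\omega_j$ and their
analogues for $\DD_2$. By admissibility, the generators and their iterated
brackets span $\DD$ over $\kk$.

Apply Lemma 5.2 to the derivations $\DD_1$ and the subfield $E_2$. It shows
that $E_2$ and $\Omega_1$ are linearly disjoint over $A_1=E_2\cap\Omega_1$.
Since $A_1\subset\kk A_1\subset E_2$, the tower property of linear
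disjointness shows that $E_2$ and $\kk A_1\Omega_1=E_1$ are linearly disjoint
over $\kk A_1$. In particular $E_1\cap E_2=\kk A_1$. The same argument
applies to $A_2=E_1\cap\Omega_2$. Therefore
\begin{equation}
E_1\text{ and }E_2\text{ are linearly disjoint over }
A:=E_1\cap E_2=\kk A_1=\kk A_2.\tag{5.3}
\end{equation}
The last two equalities say that the elements of $A$ are algebraic along both
families of Segre varieties. The next lemma is the formal counterpart of the
propagation of algebraicity in [3] and [17, Theorem 5.2].

\begin{stmt}{Lemma 5.4}
We have $A=\kk$.
\end{stmt}

\begin{proof}
Let $X_1,\dots,X_q$ be a sequence of generators and let $s=(s_1,\dots,s_q)$
be new indeterminates. The $X_j$ act on $\Omega[[s]]$ coefficientwise, and
$$
\Gamma=e^{s_1X_1}\circ\cdots\circ e^{s_qX_q}
$$
is an automorphism of $\Omega[[s]]$, hence of $\mathbb F=\Fr\Omega[[s]]$,
which fixes $C(s)$.

\smallskip\noindent
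{\bf 1.} \emph{The field $\Gamma(A)$ is algebraic over $A(s)$.} Suppose for
instance that $X_j=\partial/\partial\omega_1$. Then $e^{s_jX_j}$ fixes $A_1$
and $\omega_2,\omega_3,\dots$, and sends $\omega_1$ to $\omega_1+s_j$. So it
maps $A_1(\omega,s)$ into itself. Since $C(\xi)\subset A_1$, (5.3) shows that
$A(s)$ is algebraic over $A_1(\omega,s)$. Hence $e^{s_jX_j}$ preserves the
algebraic closure of $A(s)$ in $\mathbb F$. The same holds for the generators
in $\DD_2$, and thus for $\Gamma$.

\smallskip\noindent
{\bf 2.} \emph{The chain rule holds:} for $a\in\Omega$,
\begin{equation}
\frac{\partial\,\Gamma(a)}{\partial s_j}
=\sum_{l=1}^m\frac{\partial\,\Gamma(y_l)}{\partial s_j}\,\Gamma(\partial_la).
\tag{5.5}
\end{equation}
Indeed, the left side equals $\Gamma(W_ja)$, where
$$
W_j=e^{-s_q\operatorname{ad}X_q}\cdots e^{-s_{j+1}\operatorname{ad}X_{j+1}}X_j .
$$
This is a power series in $s$ with coefficients in $\DD$, so
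$W_ja=\sum_l(W_jy_l)\,\partial_la$. Applying $\Gamma$ gives (5.5).

\smallskip\noindent
{\bf 3.} \emph{For a suitable sequence, $\partial\Gamma(y)/\partial s$ has
rank $m$.} Choose a sequence for which this rank is maximal. Say that
$X\in\DD$ \emph{lifts} if some $\mathbb F$-combination $\tilde X$ of the
$\partial/\partial s_j$ satisfies $\tilde X\,\Gamma(a)=\Gamma(Xa)$ for all
$a\in\Omega$. By (5.5), it suffices to check this for $a=y_1,\dots,y_m$.

Append a generator $X$ to the sequence. At $s_{q+1}=0$, the new Jacobian
matrix is the old one with the extra column $\Gamma(Xy)$. By maximality, this
column is a combination of the old ones. So every generator lifts. The fields
which lift are closed under brackets and under $\kk$-linear combinations. By
admissibility all the $\partial_l$ lift, and the rank is $m$.

\smallskip\noindent
{\bf 4.} Split $s=(s',s'')$ so that $\partial\Gamma(y)/\partial s'$ is an
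invertible $m\times m$ matrix. We can then choose the lifts
$\tilde\partial_l$ to be combinations of the $\partial/\partial s'_j$. They
annihilate the field $B=\Omega(s'')$. Since
$\tilde\partial_l\,\Gamma(y_j)=\delta_{lj}$, the $\Gamma(y_j)$ are
algebraically independent over $B$. By {\bf 1}, the field $\Gamma(A)$ is
algebraic over $B(s')$, which has transcendence degree $m$ over $B$. Hence
for $a\in A$ the element $\Gamma(a)$ is algebraic over $B(\Gamma(y))$.

In other words, the monomials $\Gamma(y^\alpha a^j)$ are linearly dependent
over the constants of the $\tilde\partial_l$. They lie in the field
$\Gamma(\Omega)$, which is stable under the $\tilde\partial_l$ and has
$\Gamma(C)=C$ as its field of constants. By Lemma 5.2 they are linearly
dependent over $C$. So $a$ is algebraic over $C(y)$, that is, $a\in\kk$.
\end{proof}

\begin{proof}[Proof of Proposition 4.4]
The $g_j\in\Omega_1$ are algebraically independent over $\kk\cap\Omega_1$,
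which is algebraic over $C(\psi)$. Lemma 5.2, applied to $\DD_1$ and the
subfield $\kk$, shows that they are independent over $\kk$. By conjugation,
so are the $\bar g_j\in E_2$. By (5.3) and Lemma 5.4, the $g_j$ are even
independent over $E_2$. Hence the whole family is independent over $\kk$.
\end{proof}

\head{\S6. Finite order equivalences and uniform bounds}

\subhead{6.1. Identities between algebraic series}
Let $\Phi$ be a series obtained from finitely many series of bounded
complexity by a fixed succession of ring operations, conjugations,
differentiations and substitutions. We need two remarks.

\smallskip\noindent
{\bf 1.} The real and imaginary parts of the Taylor coefficients of $\Phi$
are polynomials over $\Q$ in the coefficients of the codes. By Hilbert's
basis theorem, the condition $\Phi=0$ is equivalent to one finite system of
polynomial equations, the same over all real closed fields.

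\smallskip\noindent
{\bf 2.} Over $\R$, the series defined by a code $\mathsf P$ is the germ
whose graph near $0$ is $\{Y=\mathsf P(x,Y)\}$, for real or complex
arguments. So the condition that $\Phi$ vanishes on some neighborhood of $0$
can be written \emph{effectively} as a first-order formula in the
coefficients of the codes.

\smallskip
Both remarks apply to equation (4.2) for an algebraic map $f$. They also
apply to admissibility, which is a finite Boolean combination of conditions
$\Phi=0$, involving the minors of $\partial\psi/\partial y$ and the
determinants of brackets of length $\le m$.

\begin{stmt}{Theorem 6.2}
There is a computable function $\beta=\beta(\nu,\ell)\ge\ell$ with the
following property. Let $K=\C$, let $\psi$ be admissible, and let $\psi$ and
$\rho'$ have complexity $\le\nu$. If $f$ solves {\rm(4.2)} modulo terms of
order $>\beta$, then {\rm(4.2)} has an algebraic solution of complexity
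$\le\beta$ with the same $\ell$-jet as $f$.
\end{stmt}

\begin{proof}
We use the ultraproduct method of [6]. Fix $\nu$ and $\ell$, and suppose that
for every $\beta\ge\ell$ there is a counterexample
$(\psi_\beta,\rho'_\beta,f_\beta)$. Take a nonprincipal ultrafilter on the
set of these $\beta$, and let $R$ be the corresponding ultrapower of $\R$. It
is a real closed field.

The integers $n,n',c,m$, the number of equations and the formats of the codes
are bounded in terms of $\nu$. They are therefore constant for almost all
$\beta$. The codes of $\psi_\beta$ and $\rho'_\beta$ thus define codes over
$R$, hence algebraic series $\psi$ and $\rho'$. By remark {\bf 1}, $\psi$ is
admissible. The coefficients of the $f_\beta$ define, one at a time, a formal
map $f$ over $R(i)$. It solves (4.2) exactly, because each coefficient of
(4.2) is a polynomial in finitely many of the data, and this polynomial
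vanishes for all large $\beta$.

Theorem 4.3, over $R$, gives an algebraic solution $F$ with the same
$\ell$-jet as $f$. Let $\nu'$ be its complexity, and represent its code by a
sequence of real codes. By remark {\bf 1}, for almost all $\beta$ the
corresponding map $F_\beta$ solves (4.2) for $(\psi_\beta,\rho'_\beta)$ and
has the $\ell$-jet of $f_\beta$. For $\beta\ge\nu'$ this is a contradiction.

So a suitable $\beta$ exists. For given $\nu,\ell,\beta$, the assertion
involves only the $\beta$-jet of $f$, and by remark {\bf 2} it is an explicit
first-order sentence about $\R$. Tarski's algorithm [26] tests
$\beta=\ell,\ell+1,\dots$ in turn until it finds one that works.
\end{proof}

\begin{proof}[Proof of Theorems 2.5 and 2.4]
For Theorem 2.5, pass to the algebraic coordinates of \S4.1 and apply Theorem
6.2 to the system $\rho'(\psi(x),\bar\psi(x),t',\tau')$.

For Theorem 2.4 we have $c=0$, and no change of coordinates is needed. Write
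$M$ as a graph over $\dim M$ of the real coordinates. After multiplication by
a constant matrix, its equations give a code for this parametrization. So
$\psi$ and $\rho'$ have complexity at most $\nu=\max(4n,D)$. Put
$k(n,D)=\beta(\nu,1)$. From a $k(n,D)$-equivalence we obtain an algebraic map
with the same invertible $1$-jet which sends $M$ into $M'$. It is onto, as
the dimensions agree. This proves (1)$\Rightarrow$(4), and the other
implications are clear.
\end{proof}

\head{\S7. Differential equations hidden in first integrals}

\subhead{7.1. Roberts' vector field}
The notation of \S\S4--6 is no longer in force. Let $w=(x,s,v,\lambda)$, with
$x,s\in\C^3$ and $v,\lambda\in\C^r$. Put $\pi=(x_1x_2x_3)^2$ and
$$
\Delta=\sum_{j=1}^3x_j^3\,\frac{\partial}{\partial s_j}
-\pi\,\partial_\lambda,
\qquad\text{where}\quad
\partial_\lambda:=\sum_{j=1}^r\lambda_j\,\frac{\partial}{\partial v_j}.
$$
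The flow of $\Delta$ is $w\mapsto w+T\,\Delta w$. A series $G(w)$ is an
\emph{invariant} if $\Delta G=0$. For $r=1$ and $\lambda=-1$ this is the
derivation underlying Roberts' example [25]. The next lemma is a form of his
key lemma, and we include a proof.

\begin{stmt}{Lemma 7.2}
There are polynomials $q_k\in\Q[x,s]$, homogeneous of degree $k$ in $s$, with
$$
q_0=x_1,\qquad q_1=x_2^2x_3^2s_1,\qquad \Delta q_k=\pi\,q_{k-1}\quad(k\ge1).
$$
\end{stmt}

\begin{proof}
Let $b=(b_1,b_2,b_3)$, $\mathbf 1=(1,1,1)$ and
$\partial=\sum_j\partial/\partial b_j$. Put
$d_1(k)=\lfloor(2k+1)/3\rfloor$ and $d_2(k)=d_3(k)=\lfloor2k/3\rfloor$. We
construct forms $p_k(b)$ of degree $k$ with
$$
p_0=1,\qquad p_1=b_1,\qquad \partial p_k=p_{k-1},\qquad
\deg_{b_j}p_k\le d_j(k).
$$
Then $q_k=x_1\pi^k\,p_k(s_1/x_1^3,s_2/x_2^3,s_3/x_3^3)$ is a polynomial with
the required properties.

Suppose that $p_{k-1}$ is known. For each $j$ choose $l\ne j$, and put
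$$
p^{(j)}(b)=\int_{-b_l}^0p_{k-1}(b+T\mathbf 1)\,dT.
$$
Then $\partial p^{(j)}=p_{k-1}$ and $\deg_{b_j}p^{(j)}\le d_j(k)$. The
differences $p^{(j)}-p^{(1)}$ are annihilated by $\partial$, so they are
binary forms of degree $k$ on $\Q^3/\Q\mathbf 1$. Such a form has degree
$\le d_j(k)$ in $b_j$ if and only if it vanishes to order at least
$k-d_j(k)$ at the point $[e_j]$ of the projective line.

The three points $[e_j]$ are distinct. Moreover $\sum_j(k-d_j(k))$ equals $k$
if $3$ divides $k$, and $k+1$ otherwise. By Hermite interpolation, there is a
binary form $\phi$ of degree $k$ such that $\phi-(p^{(j)}-p^{(1)})$ has
degree $\le d_j(k)$ in $b_j$ for $j=1,2,3$. Take $p_k=p^{(1)}+\phi$.
\end{proof}

Introduce the monomials
$$
\mu_0=x_1,\qquad \mu_j=x_2^2x_3^2s_1\lambda_j\quad(1\le j\le r),\qquad
\mu=x_1x_2^2x_3^2s_1\lambda_1\cdots\lambda_r.
$$
Let $I$ be the ideal generated by the $r+6$ entries of
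$$
\iota=(x_1^2,\ x_2^3,\ x_3^3,\ s_1^2,\ s_2,\ s_3,\
\lambda_1^2,\dots,\lambda_r^2).
$$
A monomial in $(x,s,\lambda)$ lies in $I$ exactly when it does not divide
$\mu$. To the system (2.8) attach the polynomial matrix
$\mathsf A(w)=\sum_{j=0}^r(\mu/\mu_j)\,\mathsf a_j(v)$, and consider the
problem
\begin{equation}
\Delta G=0,\qquad \mathsf A\,G-\mu\,h\equiv0\pmod I,\tag{7.3}
\end{equation}
for a vector $G(w)$ with $N_2$ components.

\begin{stmt}{Proposition 7.4}
If {\rm(7.3)} has a formal (resp.\ convergent) solution, then so does
{\rm(2.8)}. If {\rm(2.8)} has a formal (resp.\ polynomial) solution, then
{\rm(7.3)} has a formal (resp.\ polynomial) solution with real coefficients
and with $G(0)=0$.
\end{stmt}

\begin{proof}
Expand a solution $G$ of (7.3) in $(x,s,\lambda)$, and let $g_j(v)$ be the
coefficient of $\mu_j$. The coefficient of $x_1^3x_2^2x_3^2\lambda_j$ in
$\Delta G$ is $g_j-\partial g_0/\partial v_j$. So
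$g_j=\partial g_0/\partial v_j$ for $j\ge1$. The coefficient of $\mu$ in
$\mathsf AG-\mu h$ is $\sum_{j=0}^r\mathsf a_jg_j-h$, and it vanishes. Thus
$g_0$ solves (2.8).

Conversely, let $g$ solve (2.8). Taking real parts, we may assume that its
coefficients are real. Put
$$
G=\sum_{k\ge0}q_k\,\partial_\lambda^k\,g.
$$
This is a formal series, and a polynomial if $g$ is one. By Lemma 7.2 the sum
giving $\Delta G$ telescopes to zero. Since $q_k\in I$ for $k\ge2$, we have
$G\equiv\mu_0g+\sum_{j\ge1}\mu_j\,\partial g/\partial v_j$ modulo $I$. For
$l\ne j$ the monomial $\mu_l$ does not divide $\mu_j$, so
$(\mu/\mu_j)\mu_l\in I$. Hence $\mathsf AG\equiv\mu h$ modulo $I$.
\end{proof}

\head{\S8. Undecidability for nowhere minimal CR-generic manifolds}

\subhead{8.1. The manifolds attached to a differential system}
Write $w=(w_1,\dots,w_m)$, where $m=2r+6$. We use coordinates
$t=(z,\chi,\omega)$, with
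$$
z\in\C,\qquad \chi=(\chi^1,\chi^2)\in\C^{N_1}\times\C^{r+6},\qquad
\omega=(w,\eta,u)\in\C^m\times\C^{N_2}\times\C^3.
$$
Put
$$
\Theta=\chi^1\cdot\mathsf A\eta+\chi^2\cdot\iota,\qquad
\Theta'=\chi^1\cdot(\mathsf A\eta-\mu h)+\chi^2\cdot\iota,
$$
$$
\gamma_1=z^2,\qquad
\gamma_2=z^3+z^4+\sum_{l=1}^mw_l\,z^{l+4}+\Theta\,z^{m+5},\qquad
\gamma_3=z^{m+6}.
$$
The manifold $M$ is defined by
\begin{equation}
\Im w=|z|^6\,\Re(\Delta w),\qquad \Im\eta=0,\qquad
\Im u_j=\Re(\gamma_j\,\bar z^2)\quad(j=1,2,3).\tag{8.2}
\end{equation}
The manifold $M'$ is defined in the same way, with $\Theta'$ in place of
$\Theta$, and we put primes on the objects attached to it. Both are
CR-generic at $0$, with complex tangent space $\{\omega=0\}$. The equations
for $w$ and $\eta$ prescribe the first integrals. Those for $u$ will force
every equivalence to preserve $w$ and to match $\Theta$ with $\Theta'$.

Let $\zeta,\sigma$ stand for $\bar z,\bar\chi$. On $M$ the variables
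$x,\lambda$ are real, hence so is $\Delta w$. The complexification of $M$ is
therefore a graph $\bar\omega=Q(t,\zeta,\sigma)$, given by
\begin{equation}
\bar w=w-2iz^3\zeta^3\,\Delta w,\qquad\bar\eta=\eta,\qquad
\bar u_j=u_j-i(\gamma_j\zeta^2+\bar\gamma_jz^2).\tag{8.3}
\end{equation}
In particular $Q-\omega$ is divisible by $z^2\zeta^2$, and
\begin{equation}
Q=\omega-i\zeta^2\,V(t)+O(\zeta^3),\qquad
V=(0,\,0,\,2\gamma_1,\,\gamma_2,\,\gamma_3).\tag{8.4}
\end{equation}

\begin{stmt}{Lemma 8.5}
Every formal equivalence from $M$ to $M'$ has the form
$$
F(t)=\bigl(z,\ T(t),\ w,\ H(w,\eta),\ U(\omega)\bigr),
$$
where $\Delta H=0$, and it satisfies $\Theta'\circ F=\Theta$ on $\{z=0\}$.
\end{stmt}

\begin{proof}
Write $F=(f,T,\Phi)$ according to the splitting $(z,\chi,\omega)$. The
mapping equation is the following identity in $\C[[t,\zeta,\sigma]]$:
\begin{equation}
\bar\Phi(\zeta,\sigma,Q)
=Q'\bigl(F(t),\,\bar f(\zeta,\sigma,Q),\,\bar T(\zeta,\sigma,Q)\bigr).
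\tag{8.6}
\end{equation}

\noindent
{\bf 1.} \emph{The series $f$ is $z$ times a unit.} Let $U_1$ be the
$u_1$-component of $F$. Modulo $z^2\zeta^2$, the corresponding component of
(8.6) reads
$$
\bar U_1(\zeta,\sigma,\omega)\equiv U_1(z,\chi,\omega)
-2i\,f(z,\chi,\omega)^2\,\bar f(\zeta,\sigma,\omega)^2 .
$$
Since $dF(0)$ induces an isomorphism of the complex tangent spaces, the
derivative of $f$ with respect to one of the variables $(z,\chi)$ is a unit.
Differentiate the congruence with respect to this variable and to its
conjugate. We find that $z$ divides
$f(z,\chi,\omega)\,\bar f(\zeta,\sigma,\omega)$. The second factor is nonzero
and does not involve $z$, so $z$ divides $f$. The quotient is a unit because
$df(0)\ne0$.

\smallskip\noindent
{\bf 2.} Set $\zeta=0$ in (8.6). Then $Q=\omega$ and $\bar f=0$, so
$\bar\Phi(0,\sigma,\omega)=\Phi(z,\chi,\omega)$. Hence $\Phi=\Phi(\omega)$
depends only on $\omega$ and has real coefficients. Now compare the
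coefficients of $\zeta^2$ in (8.6) at $\sigma=0$, using (8.4). We obtain
\begin{equation}
\frac{\partial\Phi}{\partial\omega}(\omega)\,V(t)
=\varepsilon(\omega)\,V'(F(t)),\tag{8.7}
\end{equation}
where $\varepsilon=\bar f_\zeta(0,0,\omega)^2$ is a unit. The $\gamma_j$ have
distinct orders in $z$, so they are linearly independent over
$\C[[\omega]]$. The $w$- and $\eta$-components of (8.7) then show that the
$w$- and $\eta$-components of $\Phi$ do not depend on $u$. The
$u$-components show that each $\gamma'_j\circ F$ is a combination of
$\gamma_1,\gamma_2,\gamma_3$ with coefficients in $\C[[\omega]]$.

\smallskip\noindent
{\bf 3.} The series $\gamma_3'\circ F=f^{m+6}$ has no terms in $z^2$ or
$z^3$, so it is a multiple of $\gamma_3$ alone. Hence $f=c(\omega)z$ for a
unit $c$. Next, $\gamma'_2\circ F$ has no term in $z^2$, so for some
$c_2(\omega)$ and $c_3(\omega)$ we have
$$
c^3z^3+c^4z^4+\sum_{l=1}^m\Phi_l(\omega)\,(cz)^{l+4}
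+(\Theta'\circ F)\,(cz)^{m+5}=c_2\,\gamma_2+c_3\,z^{m+6}.
$$
The coefficients of $z^3$ and $z^4$ give $c^3=c_2=c^4$, so $c=c_2=1$. The
coefficient of $z^{l+4}$ gives $\Phi_l=w_l$. That of $z^{m+5}$ gives
$\Theta'\circ F=\Theta$ on $\{z=0\}$.

\smallskip\noindent
{\bf 4.} Let $H(w,\eta)$ be the $\eta$-component of $\Phi$. The
$\eta$-component of (8.6) now reads
$H(w-2iz^3\zeta^3\Delta w,\eta)=H(w,\eta)$. Hence $\Delta H=0$.
\end{proof}

\begin{proof}[Proof of Theorem 2.9]
Let $F$ be a formal equivalence, written as in Lemma 8.5. Since $F$ is
invertible, so is the matrix $\partial T/\partial\chi$. On $\{z=0\}$ we have
$$
T\cdot(\mathsf AH-\mu h,\ \iota)=\chi\cdot(\mathsf A\eta,\ \iota).
$$
Differentiating with respect to $\chi$, we see that the entries of
$\mathsf AH-\mu h$ lie in the ideal generated by those of $\mathsf A\eta$ and
of $\iota$. Set $\chi$, $\eta$ and $u$ equal to zero. Then $G(w)=H(w,0)$
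solves (7.3), and it converges if $F$ does. By Proposition 7.4, this proves
(2) and the direct implication in (1).

Conversely, suppose that (2.8) has a formal (resp.\ polynomial) solution.
Proposition 7.4 gives a real invariant $G$ with $G(0)=0$ and a matrix $Y(w)$,
both formal (resp.\ polynomial), such that $\mathsf AG-\mu h=Y\iota$. The map
$$
F(t)=\bigl(z,\ \chi^1,\ \chi^2-Y^{\mathsf T}\chi^1,\ w,\ \eta+G(w),\ u\bigr)
$$
is invertible and satisfies $\Theta'\circ F=\Theta$. Since $G$ is a real
invariant, (8.3) gives $\bar G(\bar w)=G(w)$ on the complexification of $M$.
So $F$ sends $M$ to $M'$. This proves (3) and completes (1).
\end{proof}

\subhead{8.8. Proof of Theorem 2.7}
By the Davis--Putnam--Robinson--Matiyasevich theorem [16], there is a
polynomial $P\in\Z[a,k_1,\dots,k_r]$ such that the set
$$
\mathcal E=\{a\in\N:\ P(a,k)=0\text{ for some }k\in\N^r\}
$$
is not recursive. Put $\theta_j=v_j\,\partial/\partial v_j$, so that
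$P(a,\theta)\,v^k=P(a,k)\,v^k$. The encoding of Diophantine equations by such
operators, and the use of a divergent series as an obstruction, follow
Denef--Lipshitz [9].

The two systems below take the form (2.8) once the $\theta^\alpha g$,
$|\alpha|\le\deg P$, are introduced as new unknowns. Their coefficients lie
in $\Z[a,v]$. So the manifolds (8.2) are defined by polynomials in
$(a,\Re t,\Im t)$ with rational coefficients.

Consider first the system, in the unknowns $g,y,e_2,\dots,e_r$,
\begin{equation}
P(a,\theta)\,g=0,\qquad
y-v_1(1+\theta_1+\dots+\theta_r)\,y+g+\sum_{j=2}^r(v_j-v_1)\,e_j=1.\tag{8.9}
\end{equation}
Let $y_N$ and $g_N$ be the coefficients of $v_1^N$ in the restrictions of $y$
and $g$ to the diagonal $v_1=\dots=v_r$. The second equation can be solved
for the $e_j$ exactly when it holds on the diagonal. This means that
$y_0=1-g_0$ and $y_N=Ny_{N-1}-g_N$ for $N\ge1$, that is,
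$$
y_N=N!\,\Bigl(1-\sum_{l\le N}\frac{g_l}{l!}\Bigr)\qquad(N\ge0).
$$
Taking $g=0$ and $y=\sum N!\,v_1^N$, we get a formal solution for every $a$.
If $a\notin\mathcal E$, the first equation forces $g=0$. Then $y_N=N!$, and
no solution converges. If $P(a,k)=0$, then $g=|k|!\,v^k$ and
$y=\sum_{N<|k|}N!\,v_1^N$ give a polynomial solution.

By Theorem 2.9, the manifolds $M_a,M'_a$ attached to (8.9) are always
formally equivalent. They are equivalent by a polynomial map if
$a\in\mathcal E$, and they are not holomorphically equivalent if
$a\notin\mathcal E$. This proves (1), (2) and (3).

Finally, consider the equation
$$
(1-v_1)\cdots(1-v_r)\,P(a,\theta)\,g=1.
$$
For $g=\sum c_kv^k$ it says that $P(a,k)\,c_k=1$ for all $k\in\N^r$. So it
has a formal solution if and only if $a\notin\mathcal E$, and Theorem 2.9(1)
gives the last assertion. \qed

\subhead{8.10. Two questions}
Our proof computes $k(n,D)$ by a search and gives no explicit estimate. How
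fast does the best such function grow? Also, the manifolds (8.2) are
holomorphically degenerate, since $\chi$ enters only through $\Theta$. Does
the equivalence problem remain undecidable among holomorphically
nondegenerate real algebraic CR manifolds?

\begin{thebibliography}{99}

\bibitem{1} M. Artin, \emph{Algebraic approximation of structures over
complete local rings}, Publ. Math. IH\'ES {\bf 36} (1969), 23--58.

\bibitem{2} M. Artin and B. Mazur, \emph{On periodic points}, Ann. of Math.
{\bf 81} (1965), 82--99.

\bibitem{3} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild,
\emph{Algebraicity of holomorphic mappings between real algebraic sets in
$\C^n$}, Acta Math. {\bf 177} (1996), 225--273.

\bibitem{4} M. S. Baouendi, N. Mir and L. P. Rothschild, \emph{Reflection
ideals and mappings between generic submanifolds in complex space}, J. Geom.
Anal. {\bf 12} (2002), 543--580.

\bibitem{5} M. S. Baouendi, L. P. Rothschild and D. Zaitsev,
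\emph{Equivalences of real submanifolds in complex space}, J. Differential
Geom. {\bf 59} (2001), 301--351.

\bibitem{6} J. Becker, J. Denef, L. Lipshitz and L. van den Dries,
\emph{Ultraproducts and approximation in local rings I}, Invent. Math.
{\bf 51} (1979), 189--203.

\bibitem{7} S. S. Chern and J. K. Moser, \emph{Real hypersurfaces in complex
manifolds}, Acta Math. {\bf 133} (1974), 219--271.

\bibitem{8} B. Coupet, F. Meylan and A. Sukhov, \emph{Holomorphic maps of
algebraic CR manifolds}, Internat. Math. Res. Notices (1999), 1--29.

\bibitem{9} J. Denef and L. Lipshitz, \emph{Power series solutions of
algebraic differential equations}, Math. Ann. {\bf 267} (1984), 213--238.

\bibitem{10} L. van den Dries, \emph{Tame topology and o-minimal structures},
Cambridge University Press, 1998.

\bibitem{11} E. R. Kolchin, \emph{Differential algebra and algebraic groups},
Academic Press, 1973.

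\bibitem{12} I. Kossovskiy, B. Lamel and L. Stolovitch, \emph{Equivalence of
three-dimensional Cauchy--Riemann manifolds and multisummability theory},
Adv. Math. {\bf 397} (2022).

\bibitem{13} I. Kossovskiy and R. Shafikov, \emph{Divergent CR-equivalences
and meromorphic differential equations}, J. Eur. Math. Soc. {\bf 18} (2016),
2785--2819.

\bib\bibitem{14} B. Lamel and N. Mir, \emph{Holomorphic versus algebraic
equivalence for deformations of real-algebraic Cauchy--Riemann manifolds},
Comm. Anal. Geom. {\bf 18} (2010), 891--925.

\bibitem{15} B. Lamel, N. Mir and G. Rond, \emph{Unique jet determination of
CR maps into Nash sets}, Adv. Math. {\bf 432} (2023).

\bibitem{16} Yu. V. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press,1993.

\bibitem{17} J. Merker, \emph{On the partial algebraicity of holomorphic
mappings between two real algebraic sets}, Bull. Soc. Math. France {\bf 129}
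(2001), 547--591; arXiv:math/9906057.

\bibitem{18} F. Meylan, N. Mir and D. Zaitsev, \emph{Approximation and
convergence of formal CR-mappings}, Internat. Math. Res. Notices (2003),
211--242.

\bibitem{19} N. Mir, \emph{Algebraic approximation in CR geometry}, J. Math.
Pures Appl. {\bf 98} (2012), 72--88.

\bibitem{20} N. Mir, \emph{Artin's approximation theorems and Cauchy--Riemann
geometry}, Methods Appl. Anal. {\bf 21} (2014), 481--502.

\bibitem{21} N. Mir, \emph{On Artin approximation for formal CR mappings},
Math. Res. Lett. {\bf 23} (2016), 221--244.

\bibitem{22} J. K. Moser and S. M. Webster, \emph{Normal forms for real
surfaces in $\C^2$ near complex tangents and hyperbolic surface
transformations}, Acta Math. {\bf 150} (1983), 255--296.

\bibitem{23} H. Poincar\'e, \emph{Les fonctions analytiques de deux variables
et la repr\'esentation conforme}, Rend. Circ. Mat. Palermo {\bf 23} (1907),
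185--220.

\bibitem{24} D. Popescu, \emph{General N\'eron desingularization and
approximation}, Nagoya Math. J. {\bf 104} (1986), 85--115.

\bibitem{25} P. Roberts, \emph{An infinitely generated symbolic blow-up in a
power series ring and a new counterexample to Hilbert's fourteenth problem},
J. Algebra {\bf 132} (1990), 461--473.

\bibitem{26} A. Tarski, \emph{A decision method for elementary algebra and
geometry}, University of California Press, 1951.

\bibitem{27} S. M. Webster, \emph{On the mapping problem for algebraic real
hypersurfaces}, Invent. Math. {\bf 43} (1977), 53--68.

\bibitem{28} D. Zaitsev, \emph{Algebraicity of local holomorphisms between
real-algebraic submanifolds of complex spaces}, Acta Math. {\bf 183} (1999),
273--305.

\end{thebibliography}

\end{document}
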